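\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\DeclareMathOperator*{\res}{res}
\DeclareMathOperator{\arcosh}{arcosh}
\title{Linear relations among $1$, $\zeta(3)$, $\zeta(5)$, and $\zeta(7)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study linear relations over $\Q$ among the first three odd values of the Riemann zeta function.

Ball and Rivoal proved that $1$, $\zeta(3)$, and $\zeta(s)$ are linearly independent over $\Q$ for some odd $s\le169$. The bound was later lowered to $145$ and to $139$, and the bound $75$ has been announced.

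In this article, we lower it to $7$. More precisely, we show that $1$, $\zeta(3)$, $\zeta(5)$, and $\zeta(7)$ span a space of dimension at least three over $\Q$. The proof attaches to two hypothetical relations a single rational matrix, made up of two Hankel blocks. We show that this matrix has bounded corank, and that its large nonzero minors would violate the product formula.
\end{abstract}

\section{Introduction}

The numbers $1,\zeta(3),\zeta(5),\zeta(7),\ldots$ are conjectured to be linearly independent over $\Q$. Ap\'ery \cite{Ap} proved that $\zeta(3)$ is irrational. Subsequently, Rivoal \cite{Ri} and Ball and Rivoal \cite{BR} proved that
$$\delta(s)=\dim_\Q\bigl(\Q+\Q\zeta(3)+\Q\zeta(5)+\cdots+\Q\zeta(s)\bigr)$$
tends to infinity with the odd integer $s$. See Fischler \cite{Fi} for a much stronger asymptotic bound.

The first question beyond Ap\'ery's theorem is to find the least $s$ with $\delta(s)\ge3$. Conjecturally, it is $5$. The upper bound $169$ appears in \cite{BR}. It was improved to $145$ by Zudilin \cite{Z2} and to $139$ by Fischler and Zudilin \cite{FZ}, and the bound $75$ was announced by Lai \cite{L1}; see also Seki \cite{Se}.

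More recently, Fauzan \cite{Fa} proved that $\zeta(5)$ is irrational by means of Hankel determinants. (Determinants had been proposed for such questions by Zudilin \cite{Z3} and Brown \cite{Br}.) Determinant methods have since given the linear independence of $1,\zeta(2),\zeta(3)$, cf.\ Tang \cite{Ta}, and of $1,\zeta(3),\zeta(4)$, cf.\ Lai \cite{L2} and Leibtag et al.\ \cite{LB}. Davidson \cite{Da} has shown that one of $\zeta(7),\zeta(9),\zeta(11),\zeta(13)$ is irrational, and Fischler, Lai, Sprang, and Zudilin \cite{FLSZ} have improved the asymptotic count of irrational odd zeta values. None of these results exhibits two odd zeta values that are linearly independent together with $1$.

In this paper, we prove the following.
\begin{enumerate}
\item[(a)] We have $\delta(7)\ge3$. That is, up to a scalar, there is at most one linear relation over $\Q$ among $1,\zeta(3),\zeta(5),\zeta(7)$.
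\item[(b)] At least one of the triples $1,\zeta(3),\zeta(5)$ and $1,\zeta(3),\zeta(7)$ is linearly independent over $\Q$. In particular, at least one of $\zeta(5)/\zeta(3)$ and $\zeta(7)/\zeta(3)$ is irrational.
\end{enumerate}
Thus the least $s$ with $\delta(s)\ge3$ is $5$ or $7$. We do not decide which: our argument needs two relations, and does not prove that $1,\zeta(3),\zeta(5)$ are linearly independent.

Each hypothetical relation gives a rational Hankel matrix, and we place the two matrices side by side. This has two effects. At a large prime, the two blocks acquire their main denominators from the same evaluation functionals, so the cost is shared. At the infinite place, a real combination of the two underlying weights decays like $e^{-4\pi y}$, although each weight decays only like $e^{-2\pi y}$.

The treatment of a single block owes much to earlier work. The functional and the shape of the rational function in Section 2 are those of Fauzan \cite{Fa}, and are related to a construction of Pr\'evost \cite{Pr}. Lai \cite{L2} attaches a functional to a linear relation as we do. Our estimates at small and large primes extend to two blocks the arguments of \cite{Fa} and \cite[Lemmas 2.2 and 2.4]{Da}. Mixtures of arcsine measures are used as in Buyarov and Rakhmanov \cite{BuR} and \cite[Lemma 2.5]{Da}. Nonvanishing is derived from a difference equation in \cite{Da} and \cite{FLSZ}, and the use of minors is taken from \cite{Da}. Our rank estimate is a difference analog of Shidlovsky's lemma. We give full proofs, and assume no result from the recent preprints.

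\section{Definitions and notations}

For $s\in\{3,5,7\}$, we put
$$f_s(x)=\sum_{m=0}^\infty\frac1{(x+m)^s}-\frac1{2x^s},\qquad
F_s(x)=\sum_{l=0}^\infty\frac{B_{2l}\,(2l+s-2)!}{(2l)!\,(s-1)!}\,x^{1-s-2l},$$
where the $B_l$ are the Bernoulli numbers. The formal series $F_s$ is even, and we also regard it as a series in $1/t$, where $t=x^2$. The \emph{degree} of a series in $\Q((1/x))$ is its largest exponent. We write $[t^{-1}]$ for the coefficient of $t^{-1}$ in an expansion at infinity, and we put
$$D_m(t)=\prod_{j=1}^m(t-j^2),\qquad z_+=\max(z,0).$$

\begin{Definition}\label{functional}
Let $K$ be a positive integer, and let $R=G/D_K$ with $G\in\Q[t]$. We define
$$\Lambda_s(R)=[t^{-1}](RF_s)-\sum_{j=1}^Kf_s(j)\res_{t=j^2}R.$$
\end{Definition}

Suppose, from now on and for a contradiction, that $\delta(7)\le2$. The vectors $(a_3,a_5,a_7)\in\Q^3$ with $\sum a_s\zeta(s)\in\Q$ then form a space of dimension at least two. So we may fix linearly independent integer vectors $(a_{\alpha,3},a_{\alpha,5},a_{\alpha,7})$, indexed by $\alpha\in\{A,B\}$, such that
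\begin{equation}\label{hyp}
X_\alpha=\sum_sa_{\alpha,s}\zeta(s)\in\Z\qquad\hbox{and}\qquad a_{A,7}=0.
\end{equation}
We write $\rho_\alpha(x)=\sum_sa_{\alpha,s}x^{-s}$, and we let $f_\alpha$, $F_\alpha$, and $\Lambda_\alpha$ be the corresponding combinations of the $f_s$, $F_s$, and $\Lambda_s$. For a positive integer $j$, we have
\begin{equation}\label{values}
f_\alpha(j)=X_\alpha-\sum_{m=1}^{j-1}\rho_\alpha(m)-\tfrac12\rho_\alpha(j)\in\Q.
\end{equation}
Hence $\Lambda_\alpha$ takes rational values.

\begin{Definition}\label{matrix}
Let $N$ be a large positive integer. We set $K=20N$, $H=26N$, and
$$(k_A,r_A,s_A)=(14N,4,5),\qquad(k_B,r_B,s_B)=(12N,6,7).$$
We put $W_\alpha=t^3D_N^{r_\alpha}/D_K$. We let $M$ be the $H\times H$ rational matrix with entries
$$M_{i,(\alpha,j)}=\Lambda_\alpha(W_\alpha t^{i+j})\qquad(0\le i<H,\ \ \alpha\in\{A,B\},\ \ 0\le j<k_\alpha).$$
\end{Definition}

Note that $\rho_\alpha$ has a pole of order at most $s_\alpha$, and that $k_\alpha+r_\alpha N=18N$ for both values of $\alpha$. Therefore
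\begin{equation}\label{deg}
\deg(W_\alpha t^{i+j})\le i-2N+2\le24N+1.
\end{equation}
We also record that
\begin{equation}\label{kappa}
H^2+k_A^2+k_B^2+2\sum_\alpha k_\alpha(r_\alpha N-K)=\kappa K^2,\qquad\kappa=\frac{29}{50}.
\end{equation}

We denote the $p$-adic valuation by $v_p$. Implied constants may depend on the data in (\ref{hyp}), but not on $N$ or $p$.

\section{Previously obtained results}

In this section, we collect the classical facts that we will use.

\begin{enumerate}
\item[(a)] By Euler--Maclaurin summation, $F_s$ is the asymptotic expansion of $f_s$, uniformly for $\operatorname{Re}x\ge0$. Both $f_\alpha$ and $F_\alpha$ satisfy
\begin{equation}\label{diff}
F(x)-F(x+1)=\tfrac12\bigl(\rho_\alpha(x)+\rho_\alpha(x+1)\bigr).
\end{equation}
For $y>0$, the Lipschitz formula gives
\begin{equation}\label{lip}
f_s(iy)-f_s(-iy)=\sum_{m\in\Z}\frac1{(iy+m)^s}=\frac{(-2\pi i)^s}{(s-1)!}\sum_{m=1}^\infty m^{s-1}e^{-2\pi my}.
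\end{equation}

\item[(b)] Let $\mathcal B$ be the linear functional on $\Q[x]$ with $\mathcal B(x^l)=B_l$. Then
\begin{equation}\label{binom}
\mathcal B\binom xm=\frac{(-1)^m}{m+1},\qquad\frac d{dx}\binom xm=\sum_{l=1}^m\frac{(-1)^{l-1}}l\binom x{m-l}.
\end{equation}
By the von Staudt--Clausen theorem, $v_p(B_{2l})\ge-1$, with equality only if $l>0$ and $p-1$ divides $2l$.

\item[(c)] The prime number theorem \cite{MV} gives
$$\sum_{p\le x}\frac{\log p}{p-1}=\log x-\gamma+o(1),$$
where $\gamma$ is Euler's constant. It also gives
$$\sum_{aK<p\le bK}g(p/K)\log p=K\int_a^bg(u)\,du+o(K)$$
for $0\le a<b$ and $g$ continuous on $[a,b]$.

\item[(d)] Elements $y_1,\ldots,y_m$ of $\Q((1/x))$ are linearly dependent over $\Q$ if and only if their Casoratian $\det(y_i(x+j))_{i,j}$ vanishes. This is Casorati's criterion for a difference field whose constants are $\Q$.

\item[(e)] Let $J\subset\{0,\ldots,m+d-1\}$ have $m$ elements. The \emph{generalized Vandermonde determinant} $\det(t_l^j)_{1\le l\le m,\,j\in J}$ equals $\pm\prod_{l<l'}(t_l-t_{l'})$ times a Schur polynomial. This polynomial has integer coefficients, and is a $d\times d$ determinant of elementary symmetric functions \cite[I.3]{Ma}. Its absolute value is therefore at most $d!\prod_l(1+|t_l|)^d$.

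\item[(f)] For measures on $\C$, we write $\E(\mu,\nu)=\iint\log|t-t'|\,d\mu\,d\nu$ and $\E(\mu)=\E(\mu,\mu)$. Let $\mu$ be a difference of two compactly supported positive measures of finite energy and equal mass. Then $\E(\mu)\le0$ \cite[Lemma I.1.8]{ST}.

The arcsine probability measure $\omega_\beta$ on $[0,\beta^2]$ has a continuous potential, and for $y\ge0$,
\begin{equation}\label{arcsine}
\int\log|y^2-t|\,d\omega_\beta(t)=2\log\frac\beta2+2\arcosh\max\Bigl(1,\frac y\beta\Bigr).
\end{equation}
\end{enumerate}

\section{The rank of the block matrix}

In this section, we show that $M$ is close to invertible. We first need the following lemma.

\begin{Lemma}\label{indep}
The series $1$, $F_A$, and $F_B$ are linearly independent over $\Q(x)$.
\end{Lemma}

\begin{proof}
Let $F$ be a nontrivial combination of $F_A$ and $F_B$ with constant coefficients. By (\ref{diff}), we have $F(x)-F(x+1)=\frac12(\rho(x)+\rho(x+1))$, where $\rho=\sum a_sx^{-s}\ne0$. Choose $s$ with $a_s\ne0$, and add up the coefficients of $(x-m)^{-s}$ over all integers $m$. On the right, we get $a_s$. If $F$ were rational, we would get $0$ on the left. So $F$ is not rational.

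Any dependence can therefore be written as $F_A+qF_B\in\Q(x)$, with $q\in\Q(x)$. Shifting and subtracting gives $(q(x+1)-q(x))F_B\in\Q(x)$. Hence $q$ is constant, which contradicts the first paragraph.
\end{proof}

\begin{Proposition}\label{rank}
The matrix $M$ has rank at least $H-36$.
\end{Proposition}

\begin{proof}
Suppose that the kernel of $M$ has dimension at least $37$. We may then impose $36$ further linear conditions. We obtain polynomials $Q_A,Q_B$, not both zero, with $\deg Q_\alpha<k_\alpha$ and
\begin{equation}\label{kernel}
\sum_\alpha\Lambda_\alpha(W_\alpha Q_\alpha t^i)=0\qquad(0\le i<H+36).
\end{equation}
Put $U_\alpha=t^3D_N^{r_\alpha}Q_\alpha$. Define a polynomial $U_0$ by requiring that $U_0/D_K$ have the same polynomial part as $\sum_\alpha U_\alpha F_\alpha/D_K$, and that
\begin{equation}\label{nodes}
U_0(j^2)=\sum_\alpha f_\alpha(j)U_\alpha(j^2)\qquad(1\le j\le K).
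\end{equation}
The coefficient of $t^{-i-1}$ in $(\sum_\alpha U_\alpha F_\alpha-U_0)/D_K$ is then the left side of (\ref{kernel}).

We now pass to the variable $x$. Write $u_\alpha(x)=U_\alpha(x^2)$, $u_0(x)=U_0(x^2)$, and $Y=u_AF_A+u_BF_B-u_0$. Then
$$\deg u_\alpha\le36N+4,\qquad\deg Y\le2K-2(H+37)=-12N-74.$$
For $e\in\{-1,0,1\}$, put $\theta_{\alpha,e}(x)=F_\alpha(x)-F_\alpha(x+e)$. By (\ref{diff}), this is a rational function whose denominator divides $(x^3-x)^7$. Put
$$z_e(x)=u_0(x+e)+\sum_\alpha u_\alpha(x+e)\theta_{\alpha,e}(x),$$
so that $Y(x+e)=\sum_\alpha u_\alpha(x+e)F_\alpha(x)-z_e(x)$.

Let $j$ be an integer with $2\le|j|\le K-1$. Since $\rho_\alpha$ is odd, (\ref{diff}) gives $\theta_{\alpha,e}(j)=f_\alpha(|j|)-f_\alpha(|j+e|)$ for either sign of $j$. So, by (\ref{nodes}),
\begin{equation}\label{zj}
z_e(j)=\sum_\alpha f_\alpha(|j|)\,u_\alpha(j+e).
\end{equation}

Consider the determinant
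$$C(x)=\det\bigl(u_A(x+e),\,u_B(x+e),\,z_e(x)\bigr)_{e=-1,0,1}.$$
Up to sign, it is the Casoratian of $u_A,u_B,Y$, shifted by an integer. Hence $(x^3-x)^7C$ is a polynomial of degree at most $60N-45$.

By (\ref{zj}), a column operation with constant coefficients makes the third column vanish at any given $j$ with $2\le|j|\le K-1$. If $2\le|j|\le N-1$, the first two columns also vanish at $j$, to orders at least $4$ and $6$. This accounts for
$$2(K-2)+20(N-2)=60N-44$$
zeros, so $C=0$. If $u_A$ and $u_B$ are linearly independent over $\Q$, it follows that $Y$ is a $\Q$-linear combination of them. This contradicts Lemma \ref{indep}.

Otherwise, $u_\alpha=c_\alpha u$ for a nonzero polynomial $u$ of degree at most $36N+4$ and constants $c_A,c_B$, not both zero. We repeat the argument with $\det(u(x+e),z_e(x))_{e=0,1}$. After multiplication by $(x^3-x)^7$, this is a polynomial of degree less than $24N$. By (\ref{zj}), it has at least $40N-4$ zeros, so it vanishes. Then $Y$ is a constant multiple of $u$, which again contradicts Lemma \ref{indep}.
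\end{proof}

\section{The main theorem}

By Proposition \ref{rank}, we may choose, for each $N$, a nonzero minor $\Delta\in\Q$ of $M$ of order $H-d$, with $0\le d\le36$. All estimates below are uniform in this choice.

We can now state our main result.

\begin{Theorem}\label{main}
\begin{enumerate}
\item[\rm(a)] The numbers $1,\zeta(3),\zeta(5),\zeta(7)$ span a vector space of dimension at least three over $\Q$.
\item[\rm(b)] For at least one $s\in\{5,7\}$, the numbers $1,\zeta(3),\zeta(s)$ are linearly independent over $\Q$.
\end{enumerate}
\end{Theorem}

Part (b) follows from part (a) and Ap\'ery's theorem. To prove part (a), it is enough to show that (\ref{hyp}) implies, for all large $N$,
\begin{align}
\sum_pv_p(\Delta)\log p&\ge\kappa K^2\log K-5.70\,K^2,\label{lower}\\
\log|\Delta|&\le\kappa K^2\log K-5.73\,K^2.\label{upper}
\end{align}
Indeed, the two left sides are equal, since $\Delta$ is a nonzero rational number.

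We will prove (\ref{lower}) in Proposition \ref{sumprop} and (\ref{upper}) in Proposition \ref{archprop}. Three lemmas on $\Lambda_\alpha$ and $\Delta$ are needed first. For a prime $p$, we put $\lambda=\lfloor\log_p7K\rfloor$.

\begin{Lemma}\label{basic}
Let $R=G/D_K$ with $G\in\Z[t]$ and $\deg R\le2K$, and put $\varphi(x)=xR(x^2)$. Suppose that, for some real $e$,
$$v_p(\varphi(m))\ge e\quad(K<m\le6K),\qquad v_p\Bigl(\res_{x=j}\varphi\Bigr)\ge e+\lambda\quad(1\le|j|\le K).$$
Then $v_p(\Lambda_\alpha(R))\ge e-(s_\alpha-1)\lambda-v_p(720)$.
\end{Lemma}

\begin{proof}
Let $\Pi$ be the polynomial part of $\varphi$. For the integers $m$ and $j$ above, we have $v_p(m-j)\le\lambda$. The partial fraction expansion therefore shows that $v_p(\Pi(m))\ge e$ at $5K$ consecutive integers. Since $\deg\Pi<5K$, the same holds at all integers. So the coefficients of $\Pi$ in the basis $\binom xm$ have valuation at least $e$.

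The polynomial $\Pi$ is odd, and a check on odd monomials gives
$$[t^{-1}](RF_s)=[x^{-1}](\Pi F_s)=\frac{\mathcal B(\Pi^{(s-2)})}{(s-1)!}.$$
By (\ref{binom}), each derivative lowers the valuation by at most $\lambda$, and so does $\mathcal B$. This handles the first term in Definition \ref{functional}.

For the second term, we have $\res_{t=j^2}R=2\res_{x=j}\varphi$, and (\ref{values}) gives $v_p(2f_\alpha(j))\ge-s_\alpha\lambda$.
\end{proof}

\begin{Lemma}\label{basis}
Let $P_i,Q_{\alpha,j}\in\Z[t]$ be monic, of degrees $i$ and $j$, for $0\le i<H$ and $0\le j<k_\alpha$. Suppose that
$$v_p\bigl(\Lambda_\alpha(W_\alpha P_iQ_{\alpha,j})\bigr)\ge\xi_i+\eta_{\alpha,j},$$
where all the $|\xi_i|$ and $|\eta_{\alpha,j}|$ are at most $T$. Then
$$v_p(\Delta)\ge\sum_i\xi_i+\sum_{\alpha,j}\eta_{\alpha,j}-72T.$$
\end{Lemma}

\begin{proof}
The matrix with entries $\Lambda_\alpha(W_\alpha P_iQ_{\alpha,j})$ arises from $M$ by row and column operations that are invertible over $\Z$. By the Cauchy--Binet formula, $\Delta$ is an integer combination of its minors of order $H-d$. Each such minor omits at most $36$ rows and $36$ columns.
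\end{proof}

\begin{Lemma}\label{integral}
Let $R=G/D_K$, where $t^3$ divides $G$. Then
$$\Lambda_s(R)=\int_0^\infty R(-y^2)\psi_s(y)\,dy,$$
where
$$\psi_s(y)=\frac{(-1)^{(s-1)/2}\,2^s\pi^{s-1}}{(s-1)!}\;y\sum_{m=1}^\infty m^{s-1}e^{-2\pi my}.$$
\end{Lemma}

\begin{proof}
With $\varphi(x)=xR(x^2)$, the product $\varphi f_s$ is holomorphic at $0$. We integrate it around the boundary of the right half of the disc $|x|\le T$, where $T>K$.

On the semicircle, $\varphi f_s$ is a fixed finite sum of odd powers of $x$, plus $O(T^{-3})$. Every odd power other than $x^{-1}$ has integral zero along the semicircle. The residue theorem therefore gives
$$\lim_{T\to\infty}\frac1{2\pi i}\int_{-iT}^{iT}\varphi f_s\,dx=\tfrac12[x^{-1}](\varphi F_s)-\sum_{j=1}^Kf_s(j)\res_{x=j}\varphi=\tfrac12\Lambda_s(R).$$
Since $\varphi$ is odd, the lemma follows from (\ref{lip}).
\end{proof}

\section{Derivation of the estimates}

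We treat the primes in three ranges, and then the infinite place.

\subsection{Small and intermediate primes}

\begin{Proposition}\label{small}
For every prime $p\le K$, we have
$$v_p(\Delta)\ge\frac{\kappa K^2}{p-1}-O(K\lambda).$$
\end{Proposition}

\begin{proof}
We take $P_i=D_i$ and $Q_{\alpha,j}=D_j$. For every integer $m$, the number $D_i(m^2)$ is divisible by $i!^2$. For $K<m\le6K$, we have
$$D_K(m^2)=K!^2\binom{m-1}K\binom{m+K}K,$$
and each binomial coefficient has valuation at most $\lambda$. The derivative of $D_K(x^2)$ at an integer $x=n$ with $1\le|n|\le K$ is $\pm(K+n)!\,(K-n)!/n$. Finally, $v_p(n!)=n/(p-1)+O(\lambda)$ for $n\le7K$.

Lemma \ref{basic} now gives
$$v_p\bigl(\Lambda_\alpha(W_\alpha D_iD_j)\bigr)\ge\frac{2(i+j+r_\alpha N-K)}{p-1}-O(\lambda).$$
We conclude by Lemma \ref{basis}, with $T=O(K)$, and by (\ref{kappa}).
\end{proof}

For larger primes, we sort the poles into residue classes. For $0\le c\le(p-1)/2$, we put
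\begin{align*}
\ell_c&=\#\{j\colon1\le|j|\le K,\ j\equiv c\bmod p\},\\
w_c&=\#\{j\colon1\le|j|\le N,\ j\equiv c\bmod p\}.
\end{align*}
Then $\sum_c\ell_c=K+\lfloor K/p\rfloor$ and $\sum_cw_c=N+\lfloor N/p\rfloor$. As $c$ runs over the nonzero classes, each of $\ell_c$ and $w_c$ takes at most two consecutive values. The value at $c=0$ differs from these by at most $2$.

\begin{Proposition}\label{medium}
Fix $\varepsilon>0$. For large $N$ and $\varepsilon K<p\le2K/7$, we have
$$v_p(\Delta)\ge\frac{\kappa K^2}{p-1}-\frac{77}{10}K-\frac{13}8p-O_\varepsilon(1).$$
\end{Proposition}

\begin{proof}
Here $p^2>7K$, so $\lambda=1$. Put $E_{\alpha,c}=r_\alpha w_c-\ell_c$. If $P$ is a product of factors $t-c^2$ with $0\le c\le(p-1)/2$, we let $n_c(P)$ be the number of factors belonging to $c$.

Let $m\equiv\pm c\bmod p$. Then $v_p(P(m^2))\ge n_c(P)$ and $v_p(D_N(m^2))\ge w_c$. If $K<m\le6K$, then $v_p(D_K(m^2))=\ell_c$. If $1\le|m|\le K$, then the derivative of $D_K(x^2)$ at $m$ has valuation $\ell_c-1$. So, for two such products $P$ and $Q$ with $\deg P<H$ and $\deg Q<k_\alpha$, Lemma \ref{basic} gives
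\begin{equation}\label{local}
v_p\bigl(\Lambda_\alpha(W_\alpha PQ)\bigr)\ge\min_c\bigl(E_{\alpha,c}+n_c(P)+n_c(Q)\bigr)-s_\alpha+1.
\end{equation}

Let $q=(p+1)/2$ be the number of classes. For a real vector $z=(z_c)$ with mean $\bar z$, write $\|z\|^2=\sum_c(z_c-\bar z)^2$. We attach polynomials to $z$ as follows. Put $P_0=1$ and $P_{i+1}=P_i\cdot(t-c^2)$, where $c$ minimizes $z_c+n_c(P_i)$, and call this minimum $\mu_i(z)$. With $n_c=n_c(P_m)$, we have $\sum_cn_c=m$. Completing the square, we get
\begin{equation}\label{greedy}
\sum_{i<m}\mu_i(z)=\sum_c\Bigl(n_cz_c+\binom{n_c}2\Bigr)\ge\frac{m^2}{2q}+m\bar z-\frac m2-\frac{\|z\|^2}2.
\end{equation}

We use the three vectors
$$z_0=\frac{10w-2\ell}3,\qquad z_A=\frac{2w-\ell}3,\qquad z_B=\frac{8w-\ell}3,$$
which satisfy $z_0+z_\alpha=E_\alpha$. We take the polynomials attached to $z_0$ for the rows, and those attached to $z_\alpha$ for the block $\alpha$. By (\ref{local}), Lemma \ref{basis} applies with $\xi_i=\mu_i(z_0)$, $\eta_{\alpha,j}=\mu_j(z_\alpha)-s_\alpha+1$, and $T=O_\varepsilon(1)$. By (\ref{greedy}) and $H=k_A+k_B$, we obtain
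\begin{align*}
v_p(\Delta)\ge\;&\frac{H^2+k_A^2+k_B^2}{2q}+\sum_\alpha k_\alpha\bar E_\alpha-\sum_\alpha k_\alpha s_\alpha\\
&-\frac{\|z_0\|^2+\|z_A\|^2+\|z_B\|^2}2-O_\varepsilon(1).
\end{align*}

Since $q\bar E_\alpha=r_\alpha N-K+O_\varepsilon(1)$, the first two terms add up to $\kappa K^2/(p-1)+O_\varepsilon(1)$. Also, $\sum_\alpha k_\alpha s_\alpha=77K/10$. Finally, $\|w\|^2$ and $\|\ell\|^2$ are at most $p/8+O(1)$. By the triangle inequality, the three squared norms add up to at most $(4^2+1^2+3^2)p/8+O(1)$.
\end{proof}

\subsection{Large primes}

In this subsection, $N$ is large and $p>2K/7$. Thus $\ell_c\le7$. For $c\ne0$, we have $w_c=1$ if $c\le N$, and $w_c=0$ otherwise. If $j$ and $j'$ are distinct integers in $[1,K]$, both congruent to $\pm c\ne0$, then $v_p(j^2-j'^2)=1$.

For an integer $m$, put $\rho_\alpha^*(m)=\rho_\alpha(m)$ if $p\nmid m$, and $\rho_\alpha^*(m)=0$ otherwise. Define $f_\alpha^*(j)$ by (\ref{values}), with $\rho_\alpha^*$ in place of $\rho_\alpha$. Let $M^*$ be the matrix obtained from $M$ by using $f_\alpha^*(j)$ in place of $f_\alpha(j)$, and put $M'=M-M^*$. Then
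\begin{equation}\label{sing}
M'_{i,(\alpha,j)}=\sum_{p\le n\le K}\gamma_{\alpha,n}\,n^{2i}\,n^{2j},\qquad\gamma_{\alpha,n}=\bigl(f_\alpha^*(n)-f_\alpha(n)\bigr)\res_{t=n^2}W_\alpha.
\end{equation}

\begin{Lemma}\label{regular}
Every minor of $M^*$ of order $m$ has valuation at least $-\min\bigl(m,(24N+3-p)_+\bigr)$.
\end{Lemma}

\begin{proof}
It is enough to show that all entries have valuation at least $-1$, and that the rows with $i\le p+2N-4$ are $p$-integral. Let $R=W_\alpha t^{i+j}$.

The term $[t^{-1}](RF_\alpha)$ depends only on the polynomial part of $R$, which lies in $\Z[t]$. It is thus an integer combination of the coefficients of the $F_s$ with $l\le\deg R$. These have valuation at least $-1$. If $i\le p+2N-4$, then $l\le p-2$ by (\ref{deg}). In that case $p$ divides the denominator of $B_{2l}$ only for $2l=p-1$, and it is then canceled by the factor $(2l+s-2)!/(2l)!$.

We next show that each class of poles makes a $p$-integral contribution to $\sum_nf_\alpha^*(n)\res_{t=n^2}R$. The class $0$ contains at most three poles, and the factor $t^3$ gives each residue a valuation of at least $6-4=2$. So let $c\ne0$, and drop the subscript $\alpha$.

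We extend $f^*$ to $\Z$ by
$$f^*(0)=X,\qquad f^*(m)-f^*(m+1)=\tfrac12\bigl(\rho^*(m)+\rho^*(m+1)\bigr).$$
The extension is even, because $\rho^*$ is odd. For $x=c+pz$ with $z\in\Z$, Taylor expansion in $\Z_p$ gives
$$f^*(x)-f^*(x+p)=\sum_{l\ge0}\Phi_l\,(pz)^l,\qquad\Phi_l\equiv\sum_sa_s\binom{-s}l\sum_{u=1}^{p-1}u^{-s-l}\pmod p,$$
with $\Phi_l\in\Z_p$. In particular, $p$ divides $\Phi_l$ for $l\le6$.

Let $S_l\in\Z_p[z]$ be the polynomial of degree $l+1$ with $S_l(0)=0$ and $S_l(z+1)-S_l(z)=z^l$. Then
$$f^*(c+pz)\equiv f^*(c)-\sum_{l\le6}\Phi_l\,p^lS_l(z)\pmod{p^7}.$$
The right side is a polynomial in $pz=x-c$ with coefficients in $\Z_p$. Moreover, for $x\equiv c\bmod p$, the number $x-c$ is given by a power series in $x^2-c^2$ with coefficients in $\Z_p$. Since $f^*$ is even, there is therefore a polynomial $g\in\Z_p[t]$ with
$$f^*(n)\equiv g(n^2)\pmod{p^7}\qquad\hbox{for all }n\equiv\pm c\bmod p.$$

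The residues of $R$ in this class have valuation at least $-6$, so we may replace $f^*(n)$ by $g(n^2)$. Write $D_K=D'D''$, where $D'$ contains the factors from the class $c$. Then $D''$ is invertible modulo $D'$ in $\Z_p[t]$. The sum of the residues of $gR$ at the roots of $D'$ thus equals $[t^{-1}](G_1/D')$ for some $G_1\in\Z_p[t]$. This lies in $\Z_p$, because $D'$ is monic.
\end{proof}

For $u>2/7$ and $0\le y\le1/20$, let $L(u,y)$ count how many of the five numbers
$$1-y,\qquad\frac{1-y}2,\qquad\frac{1+y}2,\qquad\frac{1-y}3,\qquad\frac{1+y}3$$
are at least $u$. We put
\begin{align}\label{Psi}
\Psi(u)=\;&-9(1-u)_+-\Bigl(1-\frac{5u}2\Bigr)_++\int_0^{1/20}\bigl(5L(u,y)+\min(L(u,y),1)\bigr)\,dy\notag\\
&-\min\Bigl(\frac3{10}+u,\ \frac65-u\Bigr).
\end{align}

\begin{Proposition}\label{large}
If $2K/7<p\le24N+2$, then $v_p(\Delta)\ge K\Psi(p/K)-O(1)$. If $p>24N+2$, then $v_p(\Delta)\ge0$.
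\end{Proposition}

\begin{proof}
If $p>K$, then $M'=0$, and both claims follow from Lemma \ref{regular}. So let $p\le K$.

For $c\ne0$, let $L_c$ be the number of $n\in(p,K]$ with $n\equiv\pm c\bmod p$. Then $L_c=\ell_c-2\le5$. For each such $n$, the residue of $W_\alpha$ at $n^2$ has valuation at least $r_\alpha w_c-L_c-1$. Hence
$$v_p(\gamma_{A,n})\ge4w_c-L_c-6,\qquad v_p(\gamma_{B,n})\ge6w_c-L_c-8.$$
For the at most three $n$ divisible by $p$, we have $v_p(\gamma_{\alpha,n})\ge-5$.

We expand a minor of $M'$ of order $m$, using (\ref{sing}), the Cauchy--Binet formula, and Laplace expansion along the two blocks. Each term is indexed by disjoint sets $J_A,J_B\subset[p,K]$ with $|J_A|+|J_B|=m$. Up to sign, it equals $\prod_\alpha\prod_{n\in J_\alpha}\gamma_{\alpha,n}$ times three generalized Vandermonde determinants in the numbers $n^2$. These belong to the sets $J_A\cup J_B$, $J_A$, and $J_B$.

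Suppose that $J_A$ and $J_B$ have $n_A$ and $n_B$ elements in a class $c\ne0$. This class contributes at least
\begin{equation}\label{classcost}
\binom{n_A+n_B}2+\binom{n_A}2+\binom{n_B}2+n_A(4w_c-L_c-6)+n_B(6w_c-L_c-8)
\end{equation}
to the valuation. For a given $n_A+n_B\le L_c$, the minimum of (\ref{classcost}) is the sum of the first $n_A+n_B$ terms of
\begin{align*}
&-L_c-8,\ \ -L_c-6,\ \ -L_c-4,\ \ -L_c-3,\ \ -L_c-1&&(w_c=0),\\
&-L_c-2,\ \ -L_c-1,\ \ -L_c+1,\ \ -L_c+2,\ \ -L_c+4&&(w_c=1).
\end{align*}
In either list, the first $L_c$ terms are at most $-1$. Their sum $q_c$ is as follows.
$$\begin{array}{c|rrrrrr}
L_c&0&1&2&3&4&5\\\hline
w_c=0&0&-9&-18&-27&-37&-47\\
w_c=1&0&-3&-7&-11&-16&-21
\end{array}$$
That is,
$$q_c=-9L_c-(L_c-3)_++w_c\bigl(5L_c+\min(L_c,1)\bigr),$$
and (\ref{classcost}) is at least $q_c+(L_c-n_A-n_B)$. With $L_*=\sum_{c\ne0}L_c$, we conclude that every minor of $M'$ of order $m$ has valuation at least
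$$\sum_{c\ne0}q_c+(L_*-m)_+-15.$$

Now $\Delta$ is a signed sum of products of a minor of $M'$, of some order $m$, with a minor of $M^*$ of order $H-d-m$. By Lemma \ref{regular}, we get
\begin{equation}\label{almost}
v_p(\Delta)\ge\sum_{c\ne0}q_c-\min(H-L_*,\ 24N+3-p)-15.
\end{equation}

It remains to evaluate the sums. We have $L_*=K-p+O(1)$. The $L_c$ take at most two consecutive values on the $(p-1)/2$ nonzero classes, so
$$\sum_{c\ne0}(L_c-3)_+=\Bigl(L_*-\frac{3(p-1)}2\Bigr)_+=\Bigl(K-\frac{5p}2\Bigr)_++O(1).$$
For $1\le c\le N$, the poles counted by $L_c$ are among $p+c$, $2p\pm c$, and $3p\pm c$. Hence $L_c=L(p/K,c/K)$. The sum over these $c$ equals $K$ times the integral in (\ref{Psi}), up to $O(1)$. So (\ref{almost}) gives the proposition.
\end{proof}

\subsection{Summation over the primes}

\begin{Proposition}\label{sumprop}
The inequality {\rm(\ref{lower})} holds for all large $N$.
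\end{Proposition}

\begin{proof}
Fix $\varepsilon>0$. We use Proposition \ref{small} for $p\le\varepsilon K$, and Propositions \ref{medium} and \ref{large} for the other primes. Since $\lambda\log p\le\log7K$, the error terms from the primes $p\le\varepsilon K$ add up to $O(\varepsilon K^2)$. The remaining error terms add up to $O_\varepsilon(K)$. Letting $N\to\infty$ and then $\varepsilon\to0$, we obtain
$$\sum_pv_p(\Delta)\log p\ge\kappa K^2\log K+(C_1+C_2-o(1))K^2,$$
where
$$C_1=\kappa\Bigl(\log\frac27-\gamma\Bigr)-\frac{11}5-\frac{13}{196}=-3.32771\ldots,\qquad C_2=\int_{2/7}^{6/5}\Psi(u)\,du.$$

The five numbers defining $L(u,y)$ all exceed $2/7$, and they add up to $8/3-y$. So $L(u,y)$ and $\min(L(u,y),1)$ have integrals $26/21-y$ and $5/7-y$ over $u>2/7$. Integrating the four terms of (\ref{Psi}) in order, we find that
$$C_2=-\frac{225}{98}-\frac4{245}+\frac{2837}{8400}-\Bigl(\frac9{16}-\frac{1681}{9800}\Bigr)=-2.36547\ldots.$$
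Thus $C_1+C_2>-5.6932$.
\end{proof}

\subsection{The infinite place}

For $r\in\{4,8\}$ and $y\ge0$, we put
$$V_r(y)=(r-2)\pi y-r\int_0^{1/20}\log(y^2+u^2)\,du+\int_0^1\log(y^2+u^2)\,du.$$
We also put $(h_4,b_4)=(1,17/20)$ and $(h_8,b_8)=(9/10,7/20)$.

\begin{Lemma}\label{equil}
For $r\in\{4,8\}$, there are a constant $c_r$ and a compactly supported real signed measure $\sigma_r$ of mass $h_r$ with the following properties.
\begin{enumerate}
\item[\rm(a)] The measure $|\sigma_r|$ has finite energy, and $U_r(t)=\int\log|t-t'|\,d\sigma_r(t')$ is uniformly continuous on $\C$.
\item[\rm(b)] The function $Z_r(y)=V_r(y)+c_r-2U_r(y^2)$ is nonnegative for $y\ge0$, and $Z_r(y)\ge y$ for all large $y$.
\item[\rm(c)] The numbers $\F_r=h_rc_r-\E(\sigma_r)$ satisfy $\F_4+\frac13\F_8<-5.74$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We drop the subscript $r$. Put $(x_0,x_1,x_2)=(0,1/20,1)$ and $(\nu_0,\nu_1,\nu_2)=(-1,r,-1)$, and define
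$$S(\beta)=\sum_i\nu_i\sqrt{\beta^2+x_i^2},\qquad m(\beta)=\frac{S(\beta)-S(0)}2.$$
The function $m$ increases on $[b,\infty)$. The value $m(b)$ is $1.021\ldots$ for $r=4$ and $1.009\ldots$ for $r=8$. So $m\ge h$ on $[b,\infty)$. We also have
\begin{equation}\label{Vrep}
V(y)=V(0)+4\int_0^y\arcosh\frac y\beta\,dm(\beta),
\end{equation}
since both sides have derivative $-\pi+2r\arctan20y-2\arctan y$ for $y>0$.

We define
$$\sigma=\int_0^b\omega_\beta\,dm(\beta)+(h-m(b))\,\omega_b.$$
On compact sets, the potential of $\omega_\beta$ is $O(1+|\log\beta|)$. Also, $m'$ is bounded, and $U(t)=h\log|t|+o(1)$ at infinity. This gives (a).

By (\ref{arcsine}) and (\ref{Vrep}), the function $2U(y^2)-V(y)$ is constant on $[0,b]$. Its value there is
$$c=4h\log\frac b2-4\int_0^b\frac{m(\beta)}\beta\,d\beta-V(0).$$
For $y>b$, integration by parts gives
$$Z(y)=4\int_b^y\frac{(m(\beta)-h)\,y}{\beta\sqrt{y^2-\beta^2}}\,d\beta\ge0.$$
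Since $V(y)\sim(r-2)\pi y$ and $U(y^2)=O(\log y)$ as $y\to\infty$, this proves (b).

By (\ref{arcsine}), we have $\E(\omega_\beta,\omega_{\beta'})=2\log(\max(\beta,\beta')/2)$. Hence
$$\E(\sigma)=2h^2\log\frac b2-2\int_0^b\frac{m(\beta)^2}\beta\,d\beta.$$
In both cases $2h+S(0)=6/5$, and therefore
\begin{equation}\label{Fformula}
\F=2h^2\log\frac b2-hV(0)-\frac65I+\frac12J,
\end{equation}
where $V(0)=\frac r{10}(1+\log20)-2$ and
\begin{align*}
I&=\int_0^b\frac{S(\beta)-S(0)}\beta\,d\beta=\sum_i\nu_iI_i,\\
J&=\int_0^b\frac{S(\beta)^2-S(0)^2}\beta\,d\beta=\sum_{i,j}\nu_i\nu_jJ_{ij}.
\end{align*}

These integrals are elementary. Write $q_i=\sqrt{b^2+x_i^2}$, and omit any logarithm whose coefficient is zero. Then
\begin{align*}
I_i&=q_i-x_i-x_i\log\frac{q_i+x_i}{2x_i},\\
J_{ij}&=\frac{q_iq_j-x_ix_j}2+\frac{x_i^2+x_j^2}2\log\frac{q_i+q_j}{x_i+x_j}-x_ix_j\log\frac{x_jq_i+x_iq_j}{2x_ix_j},
\end{align*}
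as may be checked by differentiating in $b$. In particular, $I_0=b$ and $J_{ii}=b^2/2$. The other values are given below, each with an error of less than $10^{-5}$.
$$\begin{array}{c|rr}
&r=4&r=8\\\hline
I_1&0.69153&0.23380\\
I_2&0.16728&0.03017\\
J_{01}&0.36628&0.06518\\
J_{02}&0.94341&0.35702\\
J_{12}&0.78542&0.24101\\\hline
I&1.74882&1.49020\\
J&-0.82429&-0.14250\\
2h^2\log(b/2)&-1.71133&-2.82361\\
-hV(0)&0.40171&-1.07693\\\hline
\F&-3.82036&-5.76003
\end{array}$$
So (\ref{Fformula}) gives $\F_4+\frac13\F_8=-5.7403\ldots$, which proves (c).
\end{proof}

\begin{Proposition}\label{archprop}
The inequality {\rm(\ref{upper})} holds for all large $N$.
\end{Proposition}

\begin{proof}
Put $\psi_\alpha=\sum_sa_{\alpha,s}\psi_s$. The coefficient of $ye^{-2\pi y}$ in $\psi_A$ is $-4\pi^2a_{A,3}+\frac43\pi^4a_{A,5}$. This is nonzero, because $\pi^2$ is irrational. So there is a real $\tau$ such that $\widetilde\psi_B=\psi_B-\tau\psi_A$ has no term $ye^{-2\pi y}$. Writing $\widetilde\psi_A=\psi_A$, we have, for $y>0$,
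\begin{equation}\label{decay}
y^6\widetilde\psi_A(y)=O\bigl((1+y)^7e^{-2\pi y}\bigr),\qquad y^6\widetilde\psi_B(y)=O\bigl((1+y)^7e^{-4\pi y}\bigr).
\end{equation}

Let $\widetilde M$ be the matrix whose $(i,(\alpha,j))$ entry is the integral of $W_\alpha(t)t^{i+j}\widetilde\psi_\alpha(y)$ over $y>0$, where $t=-y^2$. We have $W_B=W_AD_N^2$ and $k_A=k_B+2N$. So Lemma \ref{integral} gives
$$M=\widetilde M\begin{pmatrix}I&\tau C\\0&I\end{pmatrix},$$
where the $j$th column of $C$ lists the coefficients of $D_N^2t^j$. The entries of $C$ are at most $e^{O(K\log K)}$ in absolute value.

By Jacobi's identity, a minor of order $H-d$ of the triangular factor is, up to sign, a minor of order $d$ of its inverse. It is therefore also at most $e^{O(K\log K)}$. By the Cauchy--Binet formula,
$$|\Delta|\le e^{O(K\log K)}\,|\widetilde\Delta|$$
for some minor $\widetilde\Delta$ of $\widetilde M$ of order $H-d$.

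Suppose that $\widetilde\Delta$ uses $k'_\alpha$ columns from the block $\alpha$, so that $k_\alpha-36\le k'_\alpha\le k_\alpha$. We give each column its own variable of integration $y_l$, and symmetrize within each block. Then $k'_A!\,k'_B!\,\widetilde\Delta$ is the integral of the product of the weights $W_\alpha\widetilde\psi_\alpha$ and three generalized Vandermonde determinants. One determinant involves all the variables, and the other two involve the variables of one block each. We bound them by Section 3(e), and we replace each $y_l$ by $Ky_l$.

The function $\log(y^2+u^2)$ increases with $u>0$. Comparing sums with integrals, and using (\ref{decay}), we get
$$\bigl|W_\alpha(-K^2y^2)\,\widetilde\psi_\alpha(Ky)\bigr|\le K^{2(r_\alpha N-K)+O(1)}(1+y)^{O(1)}e^{-KV_\alpha(y)},$$
where $V_A=V_4$ and $V_B=\frac12(V_4+V_8)$. We collect the powers of $K$ by means of (\ref{kappa}), and obtain
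\begin{equation}\label{gas}
|\Delta|\le e^{\kappa K^2\log K+O(K\log K)}\int e^{\Theta}\prod_l(1+y_l)^{O(1)}\,dy_l.
\end{equation}
Here,
$$\Theta=\sum_{l<l'}\epsilon_{ll'}\log|y_l^2-y_{l'}^2|-K\sum_lV_{\alpha(l)}(y_l),$$
where $\alpha(l)$ is the block of $y_l$. The coefficient $\epsilon_{ll'}$ is $2$ if $\alpha(l)=\alpha(l')$, and is $1$ otherwise.

Fix $0<\eta<1/2$. For each $l$, we spread a mass $1/K$ uniformly over the circle $|t-y_l^2|=\eta$. We add $k_\alpha-k'_\alpha$ further such circles, centered at $0$, to the block $\alpha$. This gives measures $\mu_A$ and $\mu_B$ of masses $7/10$ and $3/5$.

For uniform probability measures on two circles of radius $\eta$, the quantity $\E$ is at least $\log\eta$. It is also at least the logarithm of the distance between the centers. Hence the first sum in $\Theta$ is at most
$$K^2\bigl(\E(\mu_A)+\E(\mu_A,\mu_B)+\E(\mu_B)\bigr)+O(K|\log\eta|).$$

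We now complete the square. Put $\mu_4=\mu_A+\frac12\mu_B$ and $\mu_8=\frac32\mu_B$, so that $\mu_r$ has mass $h_r$. Then
$$\E(\mu_A)+\E(\mu_A,\mu_B)+\E(\mu_B)=\E(\mu_4)+\tfrac13\E(\mu_8).$$
By Section 3(f), we have $\E(\mu_r-\sigma_r)\le0$; that is,
$$\E(\mu_r)\le2\int U_r\,d\mu_r-\E(\sigma_r).$$

Let $\theta(\eta)$ be a common modulus of continuity for $U_4$ and $U_8$. We replace the mean of $U_r$ over each circle by its value at the center, and substitute $2U_r(y^2)=V_r(y)+c_r-Z_r(y)$. A variable in the block $A$ then contributes $KV_4$, and one in the block $B$ contributes $\frac K2(V_4+V_8)$. These contributions cancel the second sum in $\Theta$, while the added circles contribute $O(K)$. We are left with
\begin{align*}
\Theta\le\;&K^2\bigl(\F_4+\tfrac13\F_8+4\theta(\eta)\bigr)+O(K|\log\eta|)\\
&-K\sum_{\alpha(l)=A}Z_4(y_l)-\frac K2\sum_{\alpha(l)=B}(Z_4+Z_8)(y_l).
\end{align*}

By Lemma \ref{equil}(b), each of the remaining one-dimensional integrals in (\ref{gas}) is $O(1)$. Hence
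$$\log|\Delta|\le\kappa K^2\log K+\bigl(\F_4+\tfrac13\F_8+4\theta(\eta)+o(1)\bigr)K^2.$$
We choose $\eta$ with $4\theta(\eta)<0.005$, and apply Lemma \ref{equil}(c).
\end{proof}

Propositions \ref{sumprop} and \ref{archprop} are incompatible. So no pair of relations (\ref{hyp}) exists, and Theorem \ref{main} is proved.

\end{document}
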